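\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hZ}{\widehat{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\introthmref}{main}
\newtheorem*{introthm}{Theorem \ref{\introthmref}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title{Commuting Cocycles and Residually Finite Groups of Type $\FP_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

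\begin{document}

\maketitle

\begin{abstract}
We show that for every $n$, every countable residually finite group embeds in a residually finite group of type $\FP_n$, and every finitely presented residually finite group embeds in a residually finite group of type $\F_n$. The overgroups are built from a family of cocycles that generalizes the commutator cocycle on the complex of affinely commutative sets. To find their finite quotients, we prove that virtual specialness of compact cube complexes is preserved by finite branching over vertices.
\end{abstract}

\section{Introduction}

Let $H$ be a countable group and let $n\ge 2$. A group is of type $\FP_n$ if its trivial module $\Z$ has a free resolution that is finitely generated in degrees at most $n$, and of type $\F_n$ if it is also finitely presented. This paper is about embedding $H$ in such a group without losing its finite quotients. Higman \cite{Higman} embedded every recursively presented group in a finitely presented one, and Leary \cite{LearySub} embedded every countable group in a group of type $\FP_2$. The analogous questions for larger $n$, discussed by Fournier-Facio and Zaremsky \cite{FFZ}, were answered this year. Bartholdi and Mikhailov \cite{BM} embed every countable group in a group of type $\FP_n$ and every finitely presented group in one of type $\F_n$, and the preprint \cite{OAI} gives a group of type $\F_\infty$ containing all finitely presented groups.

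If $H$ is residually finite, can the overgroup be residually finite too? Groups containing all finitely presented groups never are, and HNN extensions along infinite subgroups can destroy the property. For Higman's theorem the answer is no: Rauzy \cite{Rauzy} found a finitely generated residually finite group with solvable word problem that lies in no finitely presented residually finite group. His obstruction is algorithmic, and it says nothing about type $\FP_n$, or about passing from $\F_2$ to $\F_n$. To our knowledge the problem was open already for $\FP_2$ and for $\F_3$.

We solve it for every finite $n$, starting from an observation of Antol\'{\i}n-Camarena and Villarreal \cite{ACV}. On the complex of affinely commutative subsets of a group, the coboundary $g^{-1}h$ has a companion cocycle, the commutator $[g,h]$, whose holonomy need not be trivial. We replace their commuting elements by commuting homomorphisms out of $H$, which gives one cocycle for each element of $H$. Around the boundary of a one-holed torus these cocycles have non-trivial holonomy. But the boundary is null-homologous, so every \emph{additive} invariant of the homomorphisms sums to zero along it. The obstruction to passing from $\FP_n$ to $\FP_{n+1}$ is such an invariant, and this lets us kill it while keeping $H$ embedded.

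\begin{introthm}
Let $n\ge 2$. Every countable residually finite group embeds in a residually finite group of type $\FP_n$. Every finitely presented residually finite group embeds in a residually finite group of type $\F_n$.
\end{introthm}

The proof iterates a single construction, given by an explicit presentation.

\renewcommand{\introthmref}{step}
\begin{introthm}
Every group $H$ embeds in a group $P(H)$ with the following properties.
\begin{enumerate}
\item If $H$ is residually finite, then so is $P(H)$, and every finite index subgroup of $H$ is separable in $P(H)$.
\item If $H$ is of type $\FP_n$ with $n\ge1$, then $P(H)$ is of type $\FP_{n+1}$.
\item If $H$ is finitely presented, then so is $P(H)$.
\end{enumerate}
\end{introthm}

Section 2 describes the group $A(H)$ that carries the universal family of cocycles. For $H=\Z$ it is one of Leary's generalized Bestvina--Brady groups \cite{LearyFP}, and we adapt his branched covers to a height function with values in $H$. Section 3 constructs finite quotients of $A(H)$ by means of the following result, whose notation is explained in Definition \ref{branched}.

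\renewcommand{\introthmref}{special}
\begin{introthm}
Let $\hX\to X$ be a universal branched cover with deck group $\Gamma$. If $X$ is compact and virtually special and the covers $M_b$ of the vertex links are finite, then a finite index subgroup of $\Gamma$ acts freely on $\hX$ with special quotient.
\end{introthm}

For cyclic covers of Salvetti complexes, this is Conjecture 1.8 of Leary and Vankov \cite{LV}, which implies their conjectures on virtual torsion-freeness and residual finiteness of generalized Bestvina--Brady groups. Vankov treats these conjectures in the recent preprint \cite{Vankov}, and we claim no priority for those groups. Our application needs a different family of cube complexes.

Section 4 defines $P(H)$. One of its stable letters comes from Higman's rope trick \cite{Higman,LearySub}, and the use of commuting copies of a group to kill homology goes back to the mitoses of Baumslag, Dyer and Heller \cite{BDH}. With the words ``residually finite'' deleted, Theorem \ref{main} is due to Bartholdi and Mikhailov, so no novelty is claimed for the homological half of the argument taken alone. The case $n=\infty$ is not settled here.

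\section{Two models for $A(H)$}

We give a presentation first, and then an action on a CAT(0) cube complex.

Throughout, $L$ is the barycentric subdivision of a triangulated torus with an open disc removed, with a fixed total order on its vertices, and $C$ is its boundary circle. Thus $L$ is an aspherical flag complex and $C$ is a null-homologous full subcomplex. The group $\pi=\pi_1(L)$ is free on two generators, and $C$ represents their commutator $\gamma$. The letter $\Lambda$ stands for $L$, for $C$, or for a single edge of $L$. In each case $\Lambda$ is full in $L$ and $\pi_1(\Lambda)\to\pi$ is injective. For a normal subgroup $K$ of $\pi$, we write $K_\Lambda$ for its preimage in $\pi_1(\Lambda)$.

\subsection{By generators and relations}

\begin{definition}
A \emph{commuting $H$-cocycle} on $\Lambda$ with values in a group $G$ is a family of homomorphisms $x_{uv}\colon H\to G$, one for each edge $u<v$, with the following property. For each triangle $u<v<w$, the images of $x_{uv}$ and $x_{vw}$ commute, and
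\begin{equation}\label{triangle}
x_{uw}(h)=x_{uv}(h)\,x_{vw}(h)\qquad\text{for all }h\in H.
\end{equation}
\end{definition}

We also write $x_e$ for $x_{uv}$ when $e$ is the edge $u<v$, and we put $x_{vu}(h)=x_{uv}(h)^{-1}$. For fixed $h$, multiplying the elements $x_{uv}(h)$ along edge loops defines a homomorphism $\hol_h\colon\pi_1(\Lambda)\to G$, the \emph{holonomy at $h$}.

\begin{example}
Let $v\mapsto g_v$ be a simplicial map from $\Lambda$ to the complex of affinely commutative subsets of $G$ from \cite{ACV}. This means that $g_u^{-1}g_v$ and $g_v^{-1}g_w$ commute for every triangle. Then $x_{uv}(k)=(g_u^{-1}g_v)^k$ is a commuting $\Z$-cocycle, and $\hol_1$ is trivial. Since $g_u^{-1}x_{uv}(-1)g_v=[g_u,g_v]$, the holonomy $\hol_{-1}$ is, up to conjugation, the pullback of the commutator homomorphism of \cite[Theorem 1]{ACV}.
\end{example}

\begin{definition}
Let $A_\Lambda(H)$ be the group generated by symbols $x_e(h)$, subject to the relations saying that they form a commuting $H$-cocycle on $\Lambda$. Let $A_\Lambda(H,K)$ be its quotient by the normal closure of the subgroups $\hol_h(K_\Lambda)$, $h\in H$. We abbreviate $A_L(H)$ to $A(H)$.
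\end{definition}

Note that $A_\Lambda(H,1)=A_\Lambda(H)$. Let $x_1,\dots,x_l$ be the homomorphisms attached to the edges of $C$, in cyclic order. As $C$ has no triangles, $A_C(H)$ is a free product of $l$ copies of $H$. So there is a homomorphism
\begin{equation}\label{phi}
\phi\colon A_C(H)\to H,\qquad \phi(x_1(h))=h,\qquad \phi(x_i(h))=1\quad(i>1),
\end{equation}
and it satisfies $\phi(\hol_h(\gamma))=h^{\pm1}$.

\subsection{The cubical model}

Our cube complexes are finite-dimensional. We use two standard facts \cite{BH,HW}. A simply connected cube complex with flag links is CAT(0). A \emph{local isometry} between CAT(0) cube complexes, meaning a cubical map that embeds each vertex link as a full subcomplex, is an embedding with convex image.

\begin{definition}\label{branched}
Let $X$ be a connected cube complex with flag links and let $B$ be a set of vertices with connected links. For each $b\in B$ let $M_b\to\Lk(b)$ be a connected regular cover. Let $\Gamma$ be the quotient of $\pi_1(X\setminus B)$ by the normal closure of the groups $\pi_1(M_b)$. Take the regular cover of $X\setminus B$ with deck group $\Gamma$, and fill in each component of the preimage of a punctured neighborhood of each $b$ with one vertex. The resulting cube complex $\hX$ is the \emph{universal branched cover} of $X$ with these data.
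\end{definition}

For Salvetti complexes, this construction and the next lemma are due to Leary \cite{LearyFP}.

\begin{lemma}\label{cat0}
Every vertex of $\hX$ over $b\in B$ has link $M_b$, and $\hX$ is CAT(0).
\end{lemma}

\begin{proof}
By construction, the link is covered by $M_b$. For the converse, lift $b$ to a vertex $\tilde b$ of the universal cover $\widetilde X$. The direction of the geodesic from $\tilde b$ defines a map $\widetilde X\setminus\{\tilde b\}\to\Lk(b)$. Pull $M_b$ back along it and delete the points over $B$. This gives a cover of $X\setminus B$ which is trivial over the links of the other points of $B$. Its components over $\Lk(b)$ are trivial covers and one copy of $M_b$. Its monodromy therefore factors through $\Gamma$, so the kernel of $\pi_1(\Lk(b))\to\Gamma$ is exactly $\pi_1(M_b)$.

Covers of flag complexes are flag. Before the vertices are filled in, the fundamental group is normally generated by loops in their links, and these links are connected. Hence $\hX$ is simply connected.
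\end{proof}

We apply this to a standard quotient of a right-angled building \cite{Davis}. Number the vertices of $\Lambda$ as $1,\dots,r$ in increasing order. Let $\mathrm{Cone}(H)$ be the graph with one edge joining each element of $H$ to an apex $*$. The \emph{support} of $y\in\mathrm{Cone}(H)^r$ is the set $\{v:y_v\notin H\}$. Define
\[Z=Z_\Lambda(H)=\{y\in\mathrm{Cone}(H)^r:\text{the support of $y$ is empty or a simplex of }\Lambda\}.\]
This is a connected cube complex. The \emph{label} of an edge is the index of the coordinate that varies along it. The link of a vertex with support $\sigma$ is the join of $\Lk_\Lambda(\sigma)$ with $|\sigma|$ copies of the discrete set $H$. So links are flag, and two edges at a vertex span a square exactly when their labels are adjacent in $\Lambda$.

Call the vertices in $H^r$ \emph{centers}. The \emph{chamber} of a center is the union of the cubes containing it, which is a cone on $\Lambda$. The \emph{height} of a center $y$, or of its chamber, is $(y_1y_2\cdots y_r)^{-1}\in H$. Let $\Delta$ be the chamber of $\mathbf 1=(1,\dots,1)$.

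The group $T=H^{r-1}$ acts on $Z$ by
\[(g\cdot y)_i=g_{i-1}\,y_i\,g_i^{-1},\qquad\text{where } g_0=g_r=1,\]
with multiplication extended to $\mathrm{Cone}(H)$ by fixing the apex. The action preserves labels and heights, and is simply transitive on the centers of each height. For an edge $e$ with ends $u<v$, let $\tau_e(h)=\tau_{uv}(h)\in T$ have $g_i=h$ for $u\le i<v$ and $g_i=1$ otherwise. It replaces $y_u$ by $y_uh^{-1}$ and $y_v$ by $hy_v$, and conjugates the coordinates in between.

Let $B$ be the set of centers of height different from $1$. For $b\in B$, let $M_b$ be the cover of $\Lk(b)=\Lambda$ corresponding to $K_\Lambda$. Write $\hZ_\Lambda(H,K)$ for the universal branched cover. Fix a lift $z$ of $\mathbf 1$, and let $z_e$ be the vertex with support $e$ in the lift of $\Delta$ through $z$.

\begin{proposition}\label{model}
The group of all lifts of elements of $T$ to $\hZ_\Lambda(H,K)$ is $A_\Lambda(H,K)$, where $x_e(h)$ is the lift of $\tau_e(h)$ fixing $z_e$. In particular, each $x_e$ is injective, and $A_\Lambda(H,K)$ acts simply transitively on the vertices lying over centers of height $1$.
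\end{proposition}

\begin{proof}
Let $Z_1$ be the union of the chambers of height $1$. A cube containing no center has a coordinate constantly equal to $*$. We are free to choose an element of $H$ in that coordinate, so the cube lies in a chamber of height $1$. Thus $Z_1$ is the union of all cubes missing $B$, and it is a deformation retract of the connected space $Z\setminus B$.

A point of $\Delta$ is determined by the distances of its coordinates from the apex, and $T$ preserves these. So $\Delta$ is a strict fundamental domain for the action of $T$ on $Z_1$. The stabilizer of its vertex with support $\sigma=\{v_0<\dots<v_k\}$ is
\[T_\sigma=\{g: g_{i-1}=g_i\text{ for all }i\notin\sigma\}=\tau_{v_0v_1}(H)\times\dots\times\tau_{v_{k-1}v_k}(H),\]
which is trivial if $|\sigma|\le1$. Since $\Delta$ is contractible, it lifts to a strict fundamental domain $\widetilde\Delta$, with the same stabilizers, for the group of lifts of $T$ to the universal cover $\widetilde Z_1$. A group acting on a simply connected complex with a strict fundamental domain is the colimit of the stabilizers of that domain \cite[II.12.21]{BH}. As $\tau_{uw}(h)=\tau_{uv}(h)\tau_{vw}(h)$, the colimit of the $T_\sigma$ is $A_\Lambda(H)$.

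It remains to identify the loops around a center $y$ of height $h\ne1$. For each vertex $v$ of $\Lambda$ there is a unique center of height $1$ differing from $y$ only in coordinate $v$. Write it as $t_v\mathbf 1$ with $t_v\in T$. For an edge $u<v$ we claim that $t_v=t_u\tau_{uv}(h)$. After translating we may assume $t_u=1$, so that $y_u=h^{-1}$ and the other coordinates of $y$ are $1$. Then $t_v\mathbf 1$ has $h^{-1}$ in place $u$ and $h$ in place $v$, which proves the claim.

The base of the chamber of $y$ is a copy of $\Lambda$ in $Z_1$. The first half of its edge $uv$ lies in $t_u\Delta$ and the second half in $t_v\Delta$, and the halves meet at a vertex with support $\{u,v\}$. So a lift of this edge that starts in $a\widetilde\Delta$ ends in $a\,x_{uv}(h)\widetilde\Delta$. Hence a loop $\lambda$ in this copy of $\Lambda$ represents a conjugate of $\hol_h(\lambda)$. The branching data are $T$-invariant, so the subgroup of $\pi_1(Z_1)$ killed in Definition \ref{branched} is normal in $A_\Lambda(H)$. It is therefore the normal closure of the groups $\hol_h(K_\Lambda)$.
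\end{proof}

\begin{corollary}\label{cocompact}
The group $A(H)$ acts on a contractible complex with finitely many orbits of cells. Each cell stabilizer fixes its cell pointwise, and is conjugate to the trivial group, to some $x_e(H)$, or to $x_{uv}(H)\times x_{vw}(H)$ for a triangle $u<v<w$.
\end{corollary}

\begin{proof}
Take $\widetilde Z_1$ with $\Lambda=L$. By Lemma \ref{cat0}, the contractible complex $\hZ_L(H,1)$ is obtained from it by coning off copies of the universal cover of $L$. These are contractible, so $\widetilde Z_1$ is contractible too.
\end{proof}

\begin{lemma}\label{maps}
Let $\bar H$ be a quotient of $H$. There is a commutative square of equivariant cubical maps that preserve labels and base points:
\[\xymatrix{
\hZ_\Lambda(H,1)\ar[r]\ar[d]&\hZ_L(H,1)\ar[d]\\
\hZ_\Lambda(\bar H,K)\ar[r]&\hZ_L(\bar H,K).
}\]
The horizontal maps are embeddings with convex image. The homomorphism $A_\Lambda(\bar H,K)\to A_L(\bar H,K)$ is injective, and its image is $\{g: gz\in\hZ_\Lambda(\bar H,K)\}$.
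\end{lemma}

\begin{proof}
Include $Z_\Lambda$ in $Z_L$ by setting the new coordinates equal to $1$, and apply $H\to\bar H$ coordinatewise. These maps are compatible with heights and with the elements $\tau_e(h)$. They restrict to the complements of the branch sets, and send loops killed in Definition \ref{branched} to loops that are killed. So they have unique based lifts, which extend over the branch vertices because their links are connected. Uniqueness of lifts gives commutativity. Applied at $z_e$, it gives equivariance under $x_e(h)$.

The horizontal maps are local isometries. At an unbranched vertex, the image of the link is spanned by all edges with labels in $\Lambda$. At a branch vertex it is one component of the preimage of $\Lambda$ in $M_b$. Both are full subcomplexes. The last assertion now follows from the simple transitivity in Proposition \ref{model}.
\end{proof}

Taking $\bar H=H$ and $K=1$, we regard each $A_\Lambda(H)$ as a subgroup of $A(H)$. We write $D$ for the subgroup $A_C(H)\cong H*\dots*H$, on which $\phi$ is defined.

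\section{Finite quotients of $A(H)$}

A subset of a group is \emph{separable} if it is closed in the profinite topology. If a finite index subgroup $J_0$ of $J\le G$ is separable in $G$, then some finite index normal subgroup of $G$ meets $J$ inside $J_0$: just separate $J_0$ from representatives of its other cosets in $J$.

\subsection{The case of finite $H$}

A cube complex with flag links is \emph{special} if the following conditions hold.
\begin{enumerate}
\item[(S1)] Every hyperplane is two-sided and does not cross itself.
\item[(S2)] Two oriented edges with the same origin that cross the same hyperplane in the same direction are equal.
\item[(S3)] Two oriented edges with the same origin whose hyperplanes cross form a corner of a square.
\end{enumerate}
These conditions hold exactly when there is a local isometry to a Salvetti complex, and they pass to covers \cite{HW}. A complex is \emph{virtually special} if it has a special finite cover. We rely on the following separability theorem.

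\begin{theorem*}[{Haglund and Wise \cite[Corollary 7.9, Theorem 9.19]{HW}}]
Let $X$ be a compact connected special cube complex.
\begin{enumerate}
\item[\textup{(a)}] If $W$ is compact and connected and $W\to X$ is a local isometry, then $\pi_1(W)$ is separable in $\pi_1(X)$.
\item[\textup{(b)}] If hyperplanes $\hh$ and $\kk$ cross at the center $s$ of a square, then $\pi_1(\hh,s)\,\pi_1(\kk,s)$ is separable in $\pi_1(X,s)$.
\end{enumerate}
\end{theorem*}

Part (a) also applies to the finite covers of $W$. So it has this consequence:
\begin{quote}
$(\dagger)$ A principal bundle over $W$ with finite structure group becomes trivial over $W\times_XX'$ for some finite regular cover $X'\to X$.
\end{quote}

\begin{lemma}\label{extend}
Let $X$ be a compact connected special cube complex and $Q$ a finite group. For each vertex $x$, let $E_x$ be a principal $Q$-bundle over $\Lk(x)$. Then there are a finite cover $X'\to X$ and a principal $Q$-bundle over the complement of the vertices of $X'$ which restricts to $E_x$ on the link of every vertex over $x$.
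\end{lemma}

\begin{proof}
Number the hyperplanes of $X$ from $1$ to $m$. Give each edge the number of its hyperplane, and pull these numbers back to all covers. By (S1), different directions of a cube have different numbers. Truncate every cube by removing the points at $\ell^1$-distance less than $1/3$ from a vertex, so that the new faces form copies of the links. Let $X_j$ be the union of all the links and of the truncated cubes whose numbers are at most $j$. Then $X_m$ is a deformation retract of the complement of the vertices, and we are given a bundle over $X_0$. It suffices to extend a bundle $E$ from $X_{j-1}$ to $X_j$ after replacing $X$ by a finite cover.

By two-sidedness, the cubes whose largest number is $j$ are the products $c\times[0,1]$, where $c$ runs over the cubes of a compact complex $W$. After truncation they form the space
\[\{(w,s)\in W\times[0,1]:\delta(w)\le s\le1-\delta(w)\},\qquad \delta(w)=\max\{0,\tfrac13-d(w)\},\]
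where $d(w)$ is the $\ell^1$-distance to the nearest vertex of $W$. This is a cylinder on $W$, and the part of it lying in $X_{j-1}$ consists of its two ends. So $E$ extends to $X_j$ as soon as its pullbacks $E_0$ and $E_1$ along the two attaching maps $W\to X_{j-1}$ are isomorphic.

The map $W\times\{0\}\to X$ is a local isometry. Indeed, a vertex of $W$ is an edge $e$ with number $j$, and its link is the full subcomplex of the link at the origin of $e$ spanned by the neighbors of $e$ with smaller numbers. Apply $(\dagger)$ to $E_0$ and $E_1$ on each component of $W$, and pull everything back to a common finite cover. There both bundles are trivial, so $E$ extends.
\end{proof}

\begin{theorem}\label{special}
Let $\hX\to X$ be a universal branched cover with deck group $\Gamma$. If $X$ is compact and virtually special and the covers $M_b$ of the vertex links are finite, then a finite index subgroup of $\Gamma$ acts freely on $\hX$ with special quotient.
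\end{theorem}

\begin{proof}
Let $Q$ be the product of the deck groups of the $M_b$. For $b\in B$ let $E_b$ be the $Q$-bundle induced from $M_b$, and at the other vertices take trivial bundles. Applying Lemma \ref{extend} to a special finite cover of $X$, we get a special finite cover $X'$ and a bundle $E$ over the complement of its vertices. Hyperplanes miss the vertices, and each side of a hyperplane is a local isometry. So by $(\dagger)$ we may assume that $E$ is trivial over every hyperplane.

Next we make $E$ trivial over the union of any two crossing hyperplanes. Suppose that centers of squares $s$ and $s'$ lie in different components of $\hh\cap\kk$ in $X'$. The loops that go from $s$ to $s'$ in $\hh$ and return in $\kk$ represent a double coset $\pi_1(\hh)\,g\,\pi_1(\kk)$. None of them is nullhomotopic, because the intersection of two hyperplanes in the universal cover is convex and hence connected. Thus $g\notin\pi_1(\hh)\,\pi_1(\kk)$, and by (b) some finite index normal subgroup of $\pi_1(X')$ misses the double coset. Intersect these subgroups over the finitely many pairs $s,s'$, and let $X''$ be the corresponding cover. If hyperplanes $\hh''$ and $\kk''$ of $X''$ cross and lie over $\hh$ and $\kk$, then $\hh''\cap\kk''$ maps into a single component of $\hh\cap\kk$. Trivializations of $E$ over $\hh$ and $\kk$ can be chosen to agree on that component. Hence the pullback of $E$ is trivial over $\hh''\cup\kk''$.

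Complete this pullback to a compact cube complex $q\colon Y\to X''$. Over a vertex above $b\in B$ add one vertex for each component of $E_b$. Over any other vertex add one for each sheet of a trivialization on the link. All links of $Y$ are flag. The map $q$ is injective on each hyperplane and on each union of two crossing hyperplanes, since such a set is connected and lies in a trivial cover.

Condition (S1) for $Y$ follows from (S1) for $X''$. If $e$ and $f$ are as in (S2), then $qe=qf$, and injectivity on their hyperplane gives $e=f$. If $e$ and $f$ are as in (S3), then $qe$ and $qf$ form a corner of a square. The arc joining their midpoints through the center of that square lies in the union of their hyperplanes. Its lift starting at the midpoint of $e$ stays in one sheet over that union, so it ends at the midpoint of $f$. Therefore $e$ and $f$ form a corner of the lifted square, and $Y$ is special.

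Finally, let $Y_0$ be a component of $Y$. Over $X\setminus B$ it is a connected finite cover, and each of its links over $b$ is the regular cover $M_b$. So its monodromy factors through $\Gamma$, and it corresponds to a finite index subgroup $\Gamma_0\le\Gamma$. The induced map $\hX\to Y_0$ is an isomorphism on all links by Lemma \ref{cat0}. It is therefore a covering, with deck group $\Gamma_0$.
\end{proof}

\begin{corollary}\label{finite}
Let $H$ be finite and let $K$ have finite index in $\pi$. Then $A_L(H,K)$ is residually finite, and every finite index subgroup of $A_\Lambda(H,K)$ is separable in it.
\end{corollary}

\begin{proof}
The complex $Z_L(H)$ is compact. Mark each edge by the pair $(v,h)$, where $v$ is its label and $h$ specifies its image in $\mathrm{Cone}(H)$, and orient it towards the apex. Edges at a vertex have distinct marks, and span a square exactly when their labels are adjacent. So the marks define a local isometry to a Salvetti complex, and $Z_L(H)$ is special.

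Since $T$ is finite, Theorem \ref{special} gives a finite index subgroup $\Gamma_0\le A_L(H,K)$ acting freely on $\hZ_L(H,K)$ with compact special quotient. Applying (a) to a point gives residual finiteness. If $J$ has finite index in $A_\Lambda(H,K)$, then $J\cap\Gamma_0$ acts freely and cocompactly on the convex subcomplex $\hZ_\Lambda(H,K)$. By (a) it is separable, and so is $J$, which is a finite union of its cosets.
\end{proof}

\subsection{The case of residually finite $H$}

Reductions to finite data of the following kind appear, for $H=\Z$, in \cite{LV}.

\begin{lemma}\label{survive}
Let $H$ be residually finite. Let $J$ be one of the subgroups $1$, $D$, $x_e(H)$ of $A(H)$, and let $g\in A(H)\setminus J$. Then for all sufficiently small finite index normal subgroups $N\le H$ and $K\le\pi$, the image of $g$ in $A_L(H/N,K)$ is outside the image of $J$.
\end{lemma}

\begin{proof}
Let $I$ be the cubical convex hull of $z$ and $gz$ in $\hZ_L(H,1)$. It is finite, since its vertices are determined by their sides of the finitely many hyperplanes separating $z$ from $gz$. We claim that $I\to\hZ_L(H/N,K)$ is a local isometry for small $N$ and $K$. There are three kinds of vertices of $I$ to check.

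Over a center of height $1$, the map of ambient links is an isomorphism. Over a vertex with non-empty support, the map of links is induced by $H\to H/N$, and adjacency depends only on labels. So it is enough that $H\to H/N$ be injective on a certain finite set. Over a center of height $h\neq1$, take $N$ with $h\notin N$. The map of links is then $\widetilde L\to K\backslash\widetilde L$. It embeds a given finite full subcomplex as a full subcomplex once $K$ avoids finitely many non-trivial elements of $\pi$. This proves the claim.

So $I$ embeds with convex image, and geodesic edge paths from $z$ to $gz$ map to geodesic edge paths. This settles the case $J=1$, because then $gz\ne z$.

Now let $J=A_\Lambda(H)$, where $\Lambda$ is $C$ or an edge. By Lemma \ref{maps}, $gz\notin\hZ_\Lambda(H,1)$. On a geodesic edge path from $z$ to $gz$, let $f$ be the first edge outside $\hZ_\Lambda(H,1)$, and let $w$ be its origin. If the image of $g$ were in the image of $J$, convexity would put the image of $f$ in $\hZ_\Lambda(H/N,K)$. This is impossible if the label of $f$ is not in $\Lambda$.

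If the label is in $\Lambda$, then $w$ must be a branch vertex. Its link in $\hZ_\Lambda(H,1)$ is a component $\widetilde\Lambda$ of the preimage of $\Lambda$ in $\widetilde L$, whose stabilizer $\Pi\le\pi$ is cyclic or trivial. The edge $f$ is a vertex of $k\widetilde\Lambda$ for some $k\notin\Pi$. Finitely generated subgroups of free groups are separable \cite{Hall}, so $k\notin K\Pi$ for small $K$. Then the image of $f$ is outside the image of $\widetilde\Lambda$, which is the link of the image of $w$ in $\hZ_\Lambda(H/N,K)$.
\end{proof}

\begin{proposition}\label{quotients}
Let $H$ be residually finite, let $H_0\le H$ have finite index, and let $S\subseteq A(H)$ be finite. There are finite index normal subgroups $N$ of $H$ and $U$ of $A(H)$, with $N\le H_0$, such that:
\begin{enumerate}
\item $x_e^{-1}(U)=N$ for every edge $e$;
\item $\phi(D\cap U)\le N$;
\item if $J$ is $1$, $D$ or some $x_e(H)$, and $g\in S\setminus J$, then $g\notin JU$.
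\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N\le H_0$ and $K$ small enough for Lemma \ref{survive} to apply to all the pairs $(J,g)$ in (3), and put $\bar H=H/N$. The commutator $\gamma$ has order $m$ in the Heisenberg quotient of $\pi$ over $\Z/m$. So after shrinking $K$, the order $k$ of $\gamma$ in $\pi/K$ is a multiple of $|\bar H|$.

By Lemma \ref{maps}, the image of $D$ in $\bar A=A_L(\bar H,K)$ is
\[\bar D=A_C(\bar H,K)=(\bar H*\dots*\bar H)\big/\big\langle\!\big\langle\,\hol_h(\gamma)^k:h\in\bar H\,\big\rangle\!\big\rangle.\]
Formula (\ref{phi}) sends these relators to $h^{\pm k}=1$, so $\phi$ induces a homomorphism $\bar\phi\colon\bar D\to\bar H$. By Corollary \ref{finite}, the subgroups $1$, $x_e(\bar H)$, $\bar D$ and $\ker\bar\phi$ are separable in $\bar A$. Hence $\bar A$ has a finite index normal subgroup which meets each $x_e(\bar H)\cong\bar H$ trivially, meets $\bar D$ inside $\ker\bar\phi$, and separates the image of $g$ from the image of $J$ for each pair in (3). Let $U$ be its preimage.
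\end{proof}

\section{The embedding $\beta\colon H\to P(H)$}

Regard $A(H)$ as the first factor of $A(H)\times H$, and let $\beta$ be the inclusion of the second factor.

\begin{definition}
The group $P(H)$ is the multiple HNN extension of $A(H)\times H$ with a stable letter $t$, a stable letter $s_e$ for each edge $e$ of $L$, and relations
\begin{equation}\label{hnn}
t\,d\,t^{-1}=d\,\beta(\phi(d))\quad(d\in D),\qquad\qquad s_e\,x_e(h)\,s_e^{-1}=\beta(h)\quad(h\in H).
\end{equation}
\end{definition}

These relations do identify isomorphic subgroups of the base. The first identifies $D$ with the graph $D^\phi$ of $\phi$, and the others use the injectivity of $x_e$. So $\beta$ embeds $H$ in $P(H)$.

\subsection{Residual finiteness}

\begin{proposition}\label{rf}
If $H$ is residually finite, then so is $P(H)$, and $\beta(H_0)$ is separable in $P(H)$ for every finite index subgroup $H_0\le H$.
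\end{proposition}

\begin{proof}
Write $p\in P(H)$ as a reduced word, with base letters $(a_i,h_i)\in A(H)\times H$. Apply Proposition \ref{quotients} with $S=\{a_i\}$. We may require that $N\le H_0$, and that $N$ avoid all non-trivial elements among the $h_i$ and among the $\phi(a_i)^{-1}h_i$ with $a_i\in D$.

By (1) and (2), the isomorphisms in (\ref{hnn}) induce isomorphisms between subgroups of the finite group $A(H)/U\times H/N$. So $P(H)$ maps onto the corresponding multiple HNN extension $\bar P$ of this finite group. By (3) and the choice of $N$, if a letter $(a_i,h_i)$ lies outside one of the subgroups
\[1,\qquad D,\qquad D^\phi,\qquad x_e(H),\qquad\beta(H),\]
then its image lies outside the image of that subgroup. The word therefore remains reduced in $\bar P$. By Britton's lemma, the image of $p$ is non-trivial if $p\ne1$, and is outside the image of $\beta(H)$ if $p\notin\beta(H)$. Since $N\le H_0$, it is outside the finite image of $\beta(H_0)$ whenever $p\notin\beta(H_0)$. The group $\bar P$ is virtually free, hence residually finite, and both assertions follow.
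\end{proof}

\subsection{Finiteness properties}

Fix $n\ge1$. For each group $G$ of type $\FP_n$, choose a free $\Z G$-resolution $R^G$ of $\Z$ that is finitely generated in degrees at most $n$, and let $\Omega(G)$ be its module of $n$-cycles. Then $G$ is of type $\FP_{n+1}$ exactly when $\Omega(G)$ is finitely generated \cite[VIII.4]{Brown}.

Let $G$ and $P$ be of type $\FP_n$. Call an additive map $\Omega(G)\to\Omega(P)$ \emph{small} if its image lies in a finitely generated $\Z P$-submodule. Let $\mathcal O(G,P)$ be the abelian group of all additive maps modulo the small ones. The group $P$ acts on it through $\Omega(P)$.

For a homomorphism $\alpha\colon G\to P$, an \emph{$\alpha$-map} is an $\alpha$-equivariant chain map $R^G_{\le n}\to R^P$ preserving augmentations. Such maps exist, and any two are related by an equivariant chain homotopy $k$. On $\Omega(G)$ they differ by $\partial k_n$, which is small because $R^G_n$ is finitely generated. So restriction to cycles gives a well-defined class
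\[o(\alpha)\in\mathcal O(G,P).\]
The group $P$ is of type $\FP_{n+1}$ exactly when $o(\mathrm{id}_P)=0$.

\begin{lemma}\label{additive}
Let all groups below be of type $\FP_n$, and let $\alpha,\alpha'\colon G\to P$ be homomorphisms.
\begin{enumerate}
\item If $o(\alpha)=0$, then $o(\alpha\circ\theta)=0$ for every $\theta\colon G'\to G$. In particular, the vanishing of $o(\alpha)$ does not depend on the choice of $R^G$.
\item For $p\in P$ we have $o(p\alpha p^{-1})=p\cdot o(\alpha)$.
\item If $\alpha$ and $\alpha'$ have commuting images, their pointwise product satisfies $o(\alpha\alpha')=o(\alpha)+o(\alpha')$.
\item If $G=G_1\times G_2$ and $o(\alpha|_{G_i})=0$ for $i=1,2$, then $o(\alpha)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) compose chain maps, and for (2) multiply an $\alpha$-map by $p$. Part (4) follows from (1) and (3), since $\alpha$ is the pointwise product of the maps $\alpha|_{G_i}\circ\mathrm{pr}_i$.

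For (3), put $R=R^G_{\le n}$ and let $\epsilon$ be its augmentation. The homology of $R$ is $\Z$ in degree $0$, the free abelian group $\Omega(G)$ in degree $n$, and zero otherwise. The complex $R\otimes R$ consists of finitely generated free $\Z[G\times G]$-modules. By the K\"unneth formula it has no reduced homology below degree $n$, and $q_1=1\otimes\epsilon$ and $q_2=\epsilon\otimes1$ identify $H_n(R\otimes R)$ with $\Omega(G)\oplus\Omega(G)$. So there is an augmentation-preserving chain map $\delta\colon R\to R\otimes R$ equivariant for the diagonal $G\to G\times G$. There is also one $F\colon R\otimes R\to R^P$ equivariant for $(g,g')\mapsto\alpha(g)\alpha'(g')$.

Choose $u\in R_0$ with $\epsilon(u)=1$. Then
\[c\mapsto F(\delta c),\qquad c\mapsto F(q_1\delta c\otimes u),\qquad c\mapsto F(u\otimes q_2\delta c)\]
are an $\alpha\alpha'$-map, an $\alpha$-map and an $\alpha'$-map respectively. For $c\in\Omega(G)$, the cycle $\delta c-q_1\delta c\otimes u-u\otimes q_2\delta c$ is killed by $q_1$ and $q_2$, so it is a boundary. On $\Omega(G)$, the first map minus the other two therefore takes values in $F\big(\partial(R\otimes R)_{n+1}\big)$. This set lies in a finitely generated submodule of $\Omega(P)$.
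\end{proof}

\begin{lemma}\label{local}
Let $G$ act on a contractible complex $X$ with finitely many orbits of cells. Suppose each cell stabilizer is of type $\FP_n$ and fixes its cell pointwise. Then $G$ is of type $\FP_n$. If $P$ is of type $\FP_n$ and $\alpha\colon G\to P$ satisfies $o(\alpha|_{G_v})=0$ for one vertex $v$ in each orbit, then $o(\alpha)=0$.
\end{lemma}

\begin{proof}
The cellular chain modules $C_i(X)$ are of type $\FP_n$. Those with $i\ge1$ form a finite resolution of $M=\ker(C_0(X)\to\Z)$, so $M$ has a free resolution $R'$ that is finitely generated in degrees at most $n$. Resolve $C_0(X)$ by $R''=\bigoplus_v\Z G\otimes_{\Z G_v}R^{G_v}$, where $v$ runs over the chosen vertices.

The mapping cone of a chain map $R'\to R''$ over $M\subseteq C_0(X)$ is a free resolution of $\Z$. It is finitely generated in degrees at most $n$, and we use it as $R^G$. In degree $n+1$ it is $R'_n\oplus R''_{n+1}$. Taking boundaries, we see that $\Omega(G)$ is generated over $\Z G$ by finitely many elements together with the subgroups $\Omega(G_v)$. An $\alpha$-map restricts to an $\alpha|_{G_v}$-map on $R^{G_v}_{\le n}$, so it is small on each $\Omega(G_v)$. By equivariance it is small on $\Omega(G)$.
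\end{proof}

\begin{theorem}\label{step}
Every group $H$ embeds in a group $P(H)$ with the following properties.
\begin{enumerate}
\item If $H$ is residually finite, then so is $P(H)$, and every finite index subgroup of $H$ is separable in $P(H)$.
\item If $H$ is of type $\FP_n$ with $n\ge1$, then $P(H)$ is of type $\FP_{n+1}$.
\item If $H$ is finitely presented, then so is $P(H)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Proposition \ref{rf}. For (3), note that $P(H)$ is presented by finitely many copies of $H$ and finitely many stable letters, subject to commutation relations and to (\ref{triangle}) and (\ref{hnn}). Commutation can be imposed on generators. Once it holds, (\ref{triangle}) and (\ref{hnn}) are equalities between homomorphisms out of finitely generated groups, so they can be imposed on generators too.

For (2), write $P=P(H)$. By Corollary \ref{cocompact} and Lemma \ref{local}, $A(H)$ is of type $\FP_n$. So are $A(H)\times H$ and the free product $D$. Lemma \ref{local}, applied to the Bass--Serre tree, shows that $P$ is of type $\FP_n$. Thus the classes $o(x_e)$ and $o(\beta)$ in $\mathcal O(H,P)$ are defined.

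By (\ref{triangle}) and Lemma \ref{additive}(3), we have $o(x_{uw})=o(x_{uv})+o(x_{vw})$ for every triangle $u<v<w$. So $e\mapsto o(x_e)$ is an ordinary $1$-cocycle on $L$ with values in an abelian group. Since $C$ is null-homologous,
\[\sum_{i=1}^l\varepsilon_i\,o(x_i)=0,\]
where the signs $\varepsilon_i=\pm1$ compare the order of the vertices with an orientation of $C$. On the other hand, (\ref{hnn}) and Lemma \ref{additive} give
\[t\cdot o(x_1)=o(x_1)+o(\beta),\qquad t\cdot o(x_i)=o(x_i)\quad(i>1).\]
Applying $t-1$ to the sum yields $o(\beta)=0$. It follows that $o(x_e)=s_e^{-1}\cdot o(\beta)=0$ for every edge $e$ of $L$.

By Lemma \ref{additive}, $o$ now vanishes on the inclusion of each stabilizer in Corollary \ref{cocompact}. So it vanishes on $A(H)\to P$ by Lemma \ref{local}, and on $A(H)\times H\to P$ by Lemma \ref{additive}(4). A last application of Lemma \ref{local} to the Bass--Serre tree gives $o(\mathrm{id}_P)=0$.
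\end{proof}

\begin{theorem}\label{main}
Let $n\ge 2$. Every countable residually finite group embeds in a residually finite group of type $\FP_n$. Every finitely presented residually finite group embeds in a residually finite group of type $\F_n$.
\end{theorem}

\begin{proof}
Wilson \cite{Wilson} proved that every countable residually finite group embeds in a $2$-generator residually finite group. That group is of type $\FP_1$, and we apply Theorem \ref{step} to it $n-1$ times. If the given group is finitely presented, we apply Theorem \ref{step} directly to it. The result is finitely presented and of type $\FP_n$, hence of type $\F_n$.
\end{proof}

\begin{remark}
For finitely generated $H$, Wilson's theorem is not needed. Iterating Theorem \ref{step}(1) then shows that every finite index subgroup of $H$ is separable in the overgroup. So $H$ is closed in the profinite topology, and the induced map of profinite completions is injective.
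\end{remark}

\begin{corollary}
Let $n\ge2$.
\begin{enumerate}
\item There is a residually finite group of type $\FP_n$ that contains every finite group, has unsolvable word problem, and is not exact.
\item For every recursive set of natural numbers there is a residually finite group of type $\F_n$ whose word problem is at least as hard as membership in that set.
\end{enumerate}
\end{corollary}

\begin{proof}
Meskin \cite{Meskin} constructed a finitely generated residually finite group with unsolvable word problem, and Osajda \cite{Osajda} constructed one that is not exact. For (1), embed the product of these two groups and the direct sum of the finite symmetric groups. Kharlampovich, Myasnikov and Sapir \cite{KMS} constructed finitely presented residually finite groups with word problems as in (2), and we embed those. All the properties in question pass to finitely generated overgroups.
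\end{proof}

The overgroup in Theorem \ref{main} depends on $n$, and the union of the iterates of $P$ is not finitely generated. So our method leaves the following open.

\paragraph{Question.} Does every countable residually finite group embed in a residually finite group of type $\FP_\infty$?

\begin{thebibliography}{99}
\small
\bibitem{ACV} O. Antol\'{\i}n-Camarena and B. Villarreal, \emph{The complex of affinely commutative sets}, arXiv preprint, 2019.
\bibitem{BM} L. Bartholdi and R. Mikhailov, \emph{Every countable group embeds in a group of type $\FP_n$}, arXiv:2609.37562.
\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980), 1--47.
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Brown} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.
\bibitem{Davis} M. W. Davis, \emph{Buildings are CAT(0)}, in Geometry and Cohomology in Group Theory, Cambridge Univ. Press, 1998, 108--123.
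\bibitem{FFZ} F. Fournier-Facio and M. C. B. Zaremsky, \emph{Finiteness properties and Higman's rope trick}, arXiv:2607.21727.
\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.
\bibitem{Hall} M. Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. 67 (1949), 421--432.
\bibitem{Higman} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. Ser. A 262 (1961), 455--475.
\bibitem{KMS} O. Kharlampovich, A. Myasnikov and M. Sapir, \emph{Algorithmically complex residually finite groups}, arXiv:1204.6506.
\bibitem{LearyFP} I. J. Leary, \emph{Uncountably many groups of type $FP$}, Proc. London Math. Soc. 117 (2018), 246--276.
\bibitem{LearySub} I. J. Leary, \emph{Subgroups of almost finitely presented groups}, Math. Ann. 372 (2018), 1383--1391.
\bibitem{LV} I. J. Leary and V. Vankov, \emph{On the virtual and residual properties of a generalization of Bestvina--Brady groups}, arXiv:2202.08169.
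\bibitem{Meskin} S. Meskin, \emph{A finitely generated residually finite group with an unsolvable word problem}, Proc. Amer. Math. Soc. 43 (1974), 8--10.
\bibitem{OAI} OpenAI, \emph{A universal group of type $\F_\infty$}, preprint, \texttt{github.com/openai/math}, 2026.
\bibitem{Osajda} D. Osajda, \emph{Residually finite non-exact groups}, Geom. Funct. Anal. 28 (2018), 509--517.
\bibitem{Rauzy} E. Rauzy, \emph{Obstruction to a Higman embedding theorem for residually finite groups with solvable word problem}, arXiv:2002.02540.
\bibitem{Vankov} V. Vankov, \emph{Large profinite genus and extensions in Bestvina--Brady groups}, arXiv:2610.32775.
\bibitem{Wilson} J. S. Wilson, \emph{Embedding theorems for residually finite groups}, Math. Z. 174 (1980), 149--157.
\end{thebibliography}

\end{document}
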